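# Geometric control and exact boundary controllability for waves with a critically singular potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bardos–Lebeau–Rauch theorem for the wave equation with potential $\sigma/d^2$, where $d$ is the distance to the boundary. It holds on any smooth compact manifold with boundary and for every $\sigma\le 1/4$. Under the geometric control condition, the energy is equivalent to an explicit anisotropic norm of the boundary trace, and exact boundary controllability follows. The condition is also necessary when geodesics have finite order of contact with the boundary. For $L^2$ traces we find the optimal Sobolev exponents for observability and for hidden regularity. They differ whenever $\sigma\neq0$, so the one-dimensional theory does not predict the correct answer.

## 1. Introduction

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$ with boundary $\Gamma\neq\emptyset$, and let $d$ be the distance to $\Gamma$. We study

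$$\partial_t^2u+Lu=0,\qquad L=-\Delta-\frac{\sigma}{d^2}+V,\qquad \sigma=\tfrac14-\nu^2,\quad \nu>-1. \tag{1.1}$$

Here $V$ is real, bounded, independent of time, and smooth near $\Gamma$. The boundary condition, defined in §2, selects the behaviour $u\sim d^{1/2+\nu}$. The observed quantity is

$$Nu=(d^{-1/2-\nu}u)|_\Gamma .$$

The values $\nu\ge0$ give the Dirichlet (Friedrichs) realization for all $\sigma\le1/4$. The values $-1<\nu<0$ give the Neumann realization. In the notation of Jena and Shao [JS], $q=1-2\nu$ and $\mathcal N_qu=-2\nu Nu$.

### 1.1. Previous results

For $\sigma=0$, boundary observability is characterized by the geometric control condition (Bardos–Lebeau–Rauch [BLR], Burq–Gérard [BG]). For $\sigma\ne0$ the best known results are the following.

* In one dimension, Gueye [G] proved observability and the reverse inequality ("hidden regularity") at Sobolev order $\nu+\frac12$, and hence exact controllability.
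* Enciso, Shao and Vergara [ESV1] proved observability in a ball for $n\neq2$, $-\frac34<\sigma<0$ and large times. Jena and Shao [JS] extended this to all $n$ and to domains with a strictly convex foliation. Both papers allow time-dependent lower order terms.
* Wei [W] obtained the sharp time in the ball, for $V=0$ and all $\sigma<0$, by separation of variables. He also showed that the same estimate fails for $0<\sigma<\frac14$.
* De Hoop, Kykkänen and Trélat [HKT] treat full-boundary observation for a different class of operators, whose tangential part degenerates at the boundary.

The papers [ESV1, JS, W] bound the $H^1\times L^2$ norm of the data by the $L^2$ norm of $Nu$ on the whole boundary. Jena and Shao leave open exact controllability, and the range $\sigma>0$. They propose to reach controllability by proving both observability and hidden regularity at order $1-\frac q2=\nu+\frac12$.

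Propagation of singularities for such operators is due to Vasy [V] and Gannot–Wrochna [GW]. Their theorems allow rays to stick to concave parts of the boundary, so they do not yield the sharp geometric condition. A diffractive model case was treated by Pham [P].

### 1.2. Results

Near $\Gamma$ use normal coordinates $x=d$, $y\in\Gamma$, in which $g=dx^2+g_x$. Let $(\tau,\xi,\eta)$ be dual to $(t,x,y)$, and put

$$r=\tau^2-|\eta|^2_{g_x},\qquad r_0=r|_{x=0},\qquad \kappa=\tfrac12\partial_xr .$$

On $S^*M$ we set $\tau^2=1$, so that $\xi^2=r$. The geodesic vector field $\mathcal G$ satisfies $\mathcal Gx=\xi$ and $\mathcal G\xi=\kappa$. A point of $S^*M$ over $\Gamma$ is called

* *transversal* if $\xi\ne0$;
* *diffractive* if $\xi=0$ and $\kappa>0$;
* *gliding* if $\xi=0$ and $\kappa<0$.

A *generalized geodesic* ([MS], [H, §24.3]) is a curve that reflects at transversal points, at isolated times. At all other times it is differentiable with velocity $\mathcal G$, except that $\dot\xi=0$ at gliding points.

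Let $\Sigma=\mathbb R\times\Gamma$. An open set $\mathcal U\subset(0,T)\times\Gamma$ satisfies the **geometric control condition (GCC)** if every generalized geodesic on $(0,T)$ passes, at some time $t$, through a transversal or gliding point over some $y$ with $(t,y)\in\mathcal U$. This is the condition of [BLR], because a generalized geodesic is an ordinary geodesic on any interval without such points. In particular, for **every** smooth bounded domain $\Omega\subset\mathbb R^n$, the set $(0,T)\times\partial\Omega$ satisfies GCC once $T$ exceeds the length of the longest segment in $\overline\Omega$.

Fix $C_0$ with $L+C_0\ge1$. Put $\mathcal H^s=D((L+C_0)^{s/2})$ and $\mathcal E^s=\mathcal H^s\times\mathcal H^{s-1}$ for $s\in\mathbb R$. For $\nu>0$ we have $\mathcal E^1=H^1_0\times L^2$. We identify a solution with its Cauchy data. On $\Sigma$ define

$$A=D_t^2+\Delta_\Gamma,\qquad \langle D\rangle=(1+D_t^2-\Delta_\Gamma)^{1/2},\qquad \Lambda=\big(A^2+\langle D\rangle^{8/3}\big)^{1/4},$$

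$$\|f\|_{Y^s}=\big\|\langle D\rangle^{s-1}\Lambda^{1/2-\nu}f\big\|_{L^2(\Sigma)} .$$

Thus $A$ is the wave operator of the boundary. The operator $\Lambda$ measures the normal frequency, truncated from below at the Airy scale.

**Theorem 1.** *Let $\nu>-1$ and $s\in\mathbb R$, and let $\chi\in C^\infty(\Sigma)$ be real and supported in $[0,T]\times\Gamma$.*

*(a) Every solution of (1.1) satisfies $\|\chi Nu\|_{Y^s}\le C\|u\|_{\mathcal E^s}$.*

*(b) If $\{\chi\ne0\}$ satisfies GCC, then also $\|u\|_{\mathcal E^s}\le C\|\chi Nu\|_{Y^s}$.*

*(c) If no geodesic has contact of infinite order with $\Gamma$, then the estimate in (b) implies GCC.*

The trace is defined first for finite sums of eigenfunctions, and then by continuity using (a). Set

$$s_-=\min\Big(\nu+\frac12,\ \frac{2(\nu+1)}3\Big),\qquad s_+=\max\Big(\nu+\frac12,\ \frac{2(\nu+1)}3\Big).$$

**Corollary 2 (optimal Sobolev exponents).** *We always have $\|Nu\|_{L^2((0,T)\times\Gamma)}\le C\|u\|_{\mathcal E^{s_+}}$. If $\mathcal U$ satisfies GCC, then $\|u\|_{\mathcal E^{s_-}}\le C\|Nu\|_{L^2(\mathcal U)}$. In the unit ball with $V=0$, neither exponent can be improved, even with $\mathcal U=(0,T)\times\Gamma$ and $T$ large.*

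So for $\nu\ne\frac12$ there is in general no Sobolev order at which both inequalities hold. In the range of [ESV1, JS, W], observability holds at order $\frac23(\nu+1)>1$ and **fails** at the proposed order $\nu+\frac12$. For the Dirichlet problem with $0<\sigma\le\frac14$, observability holds at order $\nu+\frac12$, and hidden regularity fails there.

Define the controlled equation $w_{tt}+Lw=N^*f$ by transposition:

$$\big[(w_t,u)_{L^2(M)}-(w,u_t)_{L^2(M)}\big]_{t=0}^{t=T}=\langle f,Nu\rangle \tag{1.2}$$

for all solutions $u$ of (1.1) that are finite sums of eigenfunctions. For $\nu>0$, Green's formula shows that this is the weak form of the Dirichlet condition $2\nu\,d^{\nu-1/2}w|_\Gamma=f$.

**Corollary 3 (control).** *(a) Let $\mathcal U=\{\chi\ne0\}$ satisfy GCC. The states reached from rest at time $T$ with controls $\chi f$, $f\in(Y^s)^*$, form exactly the space $\mathcal E^{1-s}$. Any state in $\mathcal E^{1-s_-}$ can be steered to any other by a control in $L^2(\mathcal U)$.*

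*(b) If $(0,T_0)\times\Gamma_0$ satisfies GCC for some $T_0$, then the heat equation $w_t+Lw=N^*f$ is null controllable in every time $T>0$ with $f\in L^2((0,T)\times\Gamma_0)$.*

With $\Gamma_0=\Gamma$, part (b) applies to every smooth bounded Euclidean domain. Null controllability was known for convex domains [ESV2], and approximate controllability without convexity [SV]. Those papers allow more general lower order terms.

**Corollary 4 (time-dependent terms).** *Let $0<\nu<1$, and let $X$ and $d\,V_1$ be bounded and measurable on $(0,T)\times M$. Theorem 1(a) with $s=1$ holds for $u_{tt}+Lu=X\cdot(\partial_tu,\nabla u)+V_1u$. If $X=0$ and GCC holds, the map $\chi N:\mathcal E^1\to Y^1$ has closed range and finite-dimensional kernel.*

We do not claim that this kernel is trivial. For interior observation, GCC does not imply uniqueness when the potential depends on time [LLZ]. Thus our results do not contain the part of [JS] that concerns rough or time-dependent coefficients.

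**Method.** The scheme of semiclassical measures, dyadic reduction and compactness–uniqueness follows [BLR, GL, BG, BDL]. Weights like $\Lambda$ occur for the classical Neumann problem in [T, BHT]. The classical proofs link the trace to the interior through the Rellich identity, whose boundary term is zero or infinite when $\sigma\ne0$. We replace it by three arguments.

1. At frequency $\lambda$ and where $|A|\sim\rho^2$, we compare the trace with the solution in a layer of width about $\rho^2/\lambda^2$ (§3).
2. A multiplier at scale $\lambda^{-2/3}$ shows that energy does not stick to concave parts of the boundary (§4).
3. An operator-valued multiplier shows that the boundary exerts no force on a wave whose trace vanishes (§5).

## 2. Preliminaries

Throughout, $k=2\nu+1>-1$ and $\beta=\frac12-\nu=1-\frac k2$. A prime denotes $\partial_x$. We fix an even function $\phi\in C_c^\infty((-2,2))$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$.

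### 2.1. The operator

Choose $x_0\le1$ so that normal coordinates exist and $V$ is smooth for $x\le3x_0$. Put $\zeta(x)=\phi(2x/x_0)$. In this collar, write the volume element as $J\,dx\,dS$ with $J|_{x=0}=1$. Let $\varphi$ be smooth and positive in the interior of $M$, and equal to $x^{k/2}J^{-1/2}$ in the collar. The substitution $u=\varphi v$ turns $L$ into

$$\mathcal L=-\varphi^{-2}\operatorname{div}(\varphi^2\nabla\,\cdot\,)+W .$$

In the collar the measure $\varphi^2\,d\mathrm{vol}$ equals $x^k\,dx\,dS$, and

$$\mathcal L=-\partial_x^2-\frac kx\partial_x+Q(x),\qquad Q(x)=-J^{1/2}\Delta_{g_x}J^{-1/2}+J^{-1/2}(J^{1/2})''+V .$$

The family $Q(x)$ is smooth up to $x=0$ and symmetric on $L^2(\Gamma)$. The function $W$ is bounded, and equals $Q(x)1$ in the collar. Also $Nu=v|_{x=0}$.

We define $\mathcal L$, and hence $L$, by closing the form $\int(|\nabla v|^2+W|v|^2)\varphi^2\,d\mathrm{vol}$ on $C^\infty(M)$. For $k\ge1$, functions vanishing near $\Gamma$ are dense in the form domain, so this is the Friedrichs extension. Recall Hardy's inequality

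$$\int_0^\infty x^m|z|^2dx\le\frac4{(m+1)^2}\int_0^\infty x^{m+2}|z'|^2dx,\qquad m>-1,\quad z\in C_c^1([0,\infty)). \tag{2.1}$$

With $m$ slightly below $k$, together with Rellich's theorem, it shows that the resolvent is compact.

**Lemma 2.1.** *If $v\in\bigcap_mD(\mathcal L^m)$, then $v$ is smooth on $[0,2x_0]\times\Gamma$ and $v'|_{x=0}=0$. Each $C^m$ norm there is bounded by some $\mathcal H^s$ norm of $\varphi v$.*

*Proof.* Tangential difference quotients preserve the form domain. Nirenberg's argument therefore gives $v,v'\in L^2(x^kdx;H^m(\Gamma))$ for all $m$. The weak formulation, with test functions not vanishing on $\Gamma$, gives

$$v'(x)=x^{-k}\int_0^xs^kF(s)\,ds=x\int_0^1s^kF(sx)\,ds,\qquad F=Qv-\mathcal Lv .$$

By Cauchy–Schwarz, $v'=O(x^{(1-k)/2})$ in every $H^m(\Gamma)$. Each bound obtained for $v$ also applies to $\mathcal Lv$. Integrating and reinserting thus gains at least one power of $x$ at each step, until $v$ is bounded. From then on, the last expression gains one $x$-derivative at each step, and it vanishes at $x=0$. The norm bounds follow from the closed graph theorem. ∎

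### 2.2. Packets

A *packet of frequency $\lambda=1/h$* is a function

$$v=\sum_i c_ie^{-\mathrm i\omega_it}v_i,\qquad \mathcal Lv_i=\omega_i^2v_i,\qquad \lambda/2\le\omega_i\le2\lambda,\qquad \sum|c_i|^2=1,$$

with orthonormal $v_i$. In §§2–5, $v$ is a packet, $\lambda$ is large, and constants are uniform over packets. In the collar,

$$Pv=0,\qquad P=\partial_x^2+\frac kx\partial_x+R(x),\qquad R(x)=D_t^2-Q(x).$$

The semiclassical symbol of $h^2P$ is $p=r-\xi^2$.

We write $|\cdot|_0$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Sigma)$, and

$$\|z\|_I^2=\int_I|z(x)|_0^2\,x^kdx .$$

We omit $I$ when $I=(0,x_0)$, and denote the corresponding inner product by $\langle\cdot,\cdot\rangle$. If $z$ is smooth and $z'(0)=0$, then $x^kz'\to0$ as $x\to0$. Hence Green's formula for $P$ has no boundary term at $x=0$.

For $\chi\in C_c^\infty(\Sigma)$ we have $\|\chi v\|+h\|\chi v'\|\le C$. By Lemma 2.1, all derivatives of $v$ in the collar are bounded by powers of $\lambda$. We call a term *negligible* if it is $O(\lambda^{-\infty})$ in every $H^m((0,x_0)\times\Sigma)$. The notation $\operatorname{Op}$ means a properly supported semiclassical quantization on $\Sigma$, with $x$ as a parameter.

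**Lemma 2.2.** *Up to a negligible term, the tangential frequencies of $\chi v$ satisfy $\lambda/4\le-D_t\le4\lambda$ and $\langle D\rangle\le C\lambda$, with $C$ independent of $\chi$.*

*Proof.* The first assertion follows from the rapid decay of the Fourier transform of $\chi$ in $t$.

For the second, let $b$ be a symbol of order zero, compactly supported in $t$ and supported where $|\eta|\ge C(1+|\tau|)$. For large $C$ we have $r\le-c(1+\tau^2+|\eta|^2)$ there. Let $z=\zeta_1(x)\operatorname{Op}(b)v$, where $\zeta_1\in C_c^\infty([0,2x_0))$ equals $1$ on $[0,x_0]$. Gårding's inequality gives

$$\|z\|^2+\|h\nabla_{t,x,y}z\|^2\le C\big|\langle h^2[P,\zeta_1\operatorname{Op}(b)]v,z\rangle\big|+O(h^\infty).$$

Up to $O(h^\infty)$, the right side is at most $Ch$ times the left side formed with slightly larger cutoffs. Iteration gives $\|z\|=O(h^\infty)$. Interpolation with the polynomial bounds shows that $z$ is negligible. ∎

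Take $\Psi=\phi(h\langle D\rangle/C_1)$ with $C_1$ large. Then $1-\Psi$, applied to $\chi v$ or to any of its derivatives, is negligible. Put

$$B(x)=\Psi\big(Q(0)-Q(x)\big)\Psi,\qquad \mathcal P=\partial_x^2+\frac kx\partial_x+A+B(x).$$

The operator $B(x)$ is bounded and self-adjoint.

Call a family $Z$ of operators on $L^2(\Sigma)$ *regular* if $\|\operatorname{ad}_A^mZ\|\le C_m\lambda^m$ for all $m\ge0$. The operator $A$ commutes with $\Psi$, and commutation with $A$ raises the order of a differential operator by at most one. Hence $B(x)/(\lambda^2x)$ and $B'(x)/\lambda^2$ are regular, uniformly in $x$. Since $Q(0)=-\Delta_\Gamma+W|_\Gamma$, we also have

$$\mathcal P(\chi v)=\lambda Z(x)\tilde\chi v+\text{negligible}. \tag{2.2}$$

Here $\tilde\chi=1$ near $\operatorname{supp}\chi$, and $Z=h([P,\chi]+\chi W|_\Gamma)\Psi$ is regular.

For $\theta\in C_c^\infty(\mathbb R)$, writing $\theta(sA)$ as a Fourier integral gives

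$$\|[\theta(sA),Z]\|\le C_\theta\, s\,\|[A,Z]\|,\qquad s>0. \tag{2.3}$$

If $Z$ is regular, $\rho\ge\lambda^{2/3}$, and $\tilde\theta=1$ near $\operatorname{supp}\theta$, then

$$\theta(A/\rho^2)\,Z\,\big(1-\tilde\theta(A/\rho^2)\big)=O(\lambda^{-\infty}). \tag{2.4}$$

Indeed, $Z$ may be replaced here by its $m$-fold commutator with an intermediate cutoff. By (2.3), this commutator is $O((\lambda/\rho^2)^m)=O(\lambda^{-m/3})$.

## 3. The boundary layer

**Lemma 3.1.** *Fix $\theta\in C_c^\infty(\mathbb R)$ and $\chi\in C_c^\infty(\Sigma)$. For $\lambda^{2/3}\le\rho\le4C_1\lambda$, put $z=\theta(A/\rho^2)\chi v$ and $\mathsf n=\rho^\beta|z(0)|_0$. There is $\epsilon_0\in(0,1]$ such that, for every fixed $S\ge1$,*

$$|z'(x)|_0^2+\rho^2|z(x)|_0^2\le C_S\,\rho^k(\mathsf n^2+\lambda^2/\rho),\qquad 0\le x\le S/\rho, \tag{3.1}$$

$$\mathsf n^2\le C\big(\rho^{2-k}|z(x)|_0^2+\lambda^2/\rho\big),\qquad 0\le x\le\epsilon_0/\rho. \tag{3.2}$$

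*Proof.* Let $\mathsf m=\sup_{x\le S/\rho}|\mathcal Pz|_0$. On this interval $\|B(x)\|\le CS\lambda^2/\rho\le CS\rho^2$. Integrating $(x^kz')'$ gives

$$|z'(x)|_0\le\frac x{k+1}\Big(C_S\rho^2\sup_{[0,x]}|z|_0+\mathsf m\Big).$$

Gronwall's inequality yields

$$\sup_{x\le S/\rho}\big(|z|_0+\rho^{-1}|z'|_0\big)\le C_S\big(|z(0)|_0+\rho^{-2}\mathsf m\big). \tag{3.3}$$

For $x\le1/\rho$ it follows that $|z(x)-z(0)|_0\le Cx^2(\rho^2|z(0)|_0+\mathsf m)$. Therefore, for small $\epsilon_0$,

$$|z(0)|_0\le2|z(x)|_0+C\rho^{-2}\mathsf m,\qquad x\le\epsilon_0/\rho. \tag{3.4}$$

It remains to prove $\mathsf m\le C_S\lambda\rho^{(k+1)/2}$. Consider the assertion

$$\sup_{x\le S/\rho}|\theta(A/\rho^2)\chi v|_0\le C_{\theta,\chi,S}\,\rho^{(k+1)/2}\lambda^\alpha\quad\text{for all }\theta,\chi. \tag{$*_\alpha$}$$

It holds for some $\alpha$ by the polynomial bounds. By (2.2),

$$\mathcal Pz=[B,\theta(A/\rho^2)]\chi v+\lambda\theta(A/\rho^2)Z\tilde\chi v+\text{negligible}. \tag{3.5}$$

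By (2.3) the commutator has norm at most $C\lambda^3x/\rho^2$, which is at most $CS\lambda$ here. By (2.4) we may insert $\tilde\theta(A/\rho^2)$ in front of $\chi v$ and $\tilde\chi v$. Thus $(*_\alpha)$ implies $\mathsf m\le C\lambda^{1+\alpha}\rho^{(k+1)/2}$.

Now average (3.4) against $x^kdx$, use $\|z\|\le C$, and apply (3.3). This gives

$$\sup_{x\le S/\rho}|z|_0\le C\rho^{(k+1)/2}(1+\lambda^{\alpha-1/3}).$$

After finitely many steps we reach $(*_0)$, and with it the bound on $\mathsf m$. ∎

Averaging (3.2) gives

$$\mathsf n^2\le C\big(\rho^3\|z\|^2_{(0,1/\rho)}+\lambda^2/\rho\big). \tag{3.6}$$

We now decompose in $A$. For $j\in\mathbb Z$ let $\rho_j=2^{|j|}\lambda^{2/3}$, and set

$$\Pi_0=\phi(A/\rho_0^2),\qquad \Pi_{\pm j}=\mathbf 1_{\pm A>0}\big(\phi(A/\rho_j^2)-\phi(4A/\rho_j^2)\big)\quad(j\ge1).$$

Then $\sum\Pi_j=1$ and $\frac12\le\sum\Pi_j^2\le1$. For $j\neq0$ we have $\rho_j^2/4\le|A|\le2\rho_j^2$ on the range of $\Pi_j$. Put

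$$z_j=\Pi_j\chi v,\qquad \mathsf n_j=\rho_j^\beta|z_j(0)|_0 .$$

The indices with $\rho_j>4C_1\lambda$ contribute a negligible total, and we omit them from now on. By Lemma 2.2, with $u=\varphi v$,

$$\|\chi Nu\|_{Y^s}^2\asymp\lambda^{2s-2}\sum_j\mathsf n_j^2\qquad\text{up to }O(\lambda^{-\infty}). \tag{3.7}$$

For $0<\delta\le\delta_0$ define

$$\ell_j=\delta\rho_j^2/\lambda^2,\qquad E_j=\ell_j^{-1}\big(\|z_j'\|^2_{(0,\ell_j)}+\rho_j^2\|z_j\|^2_{(0,\ell_j)}\big).$$

We fix $\delta_0\le1$ so small that $2\ell_j\le x_0/2$, and that $\|B(x)\|\le\rho_j^2/8$ for $x\le2\ell_j$. Note that

$$\sum_j\ell_j\le C\delta,\qquad \ell_j\rho_j=\delta\,8^{|j|}.$$

**Proposition 3.2.** *Suppose $\delta8^{|j|}\ge2$. If $j>0$, then, with $C$ independent of $\delta$,*

$$E_j\le C(\mathsf n_j^2+\lambda^2\ell_j),\qquad \mathsf n_j^2\le C\lambda^2\big(\delta^{-1}\|z_j\|^2_{(0,2\ell_j)}+\ell_j\big). \tag{3.8}$$

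*If $j<0$, then*

$$E_j+\mathsf n_j^2\le C_\delta\,2^{-|j|}\lambda^2. \tag{3.9}$$

*Proof.* We drop the index $j$. For $x\le2\ell$ the commutator in (3.5) has norm at most $C\delta\lambda$, so $\|\mathcal Pz\|_{(0,2\ell)}\le C\lambda$. With $\vartheta=\phi(x/\ell)$, integration by parts gives

$$\|(\vartheta z)'\|^2-\langle(A+B)\vartheta z,\vartheta z\rangle=\|\vartheta'z\|^2-\operatorname{Re}\langle\vartheta\mathcal Pz,\vartheta z\rangle. \tag{3.10}$$

Suppose $j<0$. The second term on the left is then at least $\rho^2\|\vartheta z\|^2/8$, so $\ell E\le C(\ell^{-2}+\lambda^2\rho^{-2})$. By (3.6) and $\rho\ell\ge2$,

$$E+\mathsf n^2\le C(\rho\ell E+\lambda^2/\rho)\le C\lambda^2(\delta^{-2}8^{-|j|}+\rho^{-1}).$$

This proves (3.9).

Suppose $j>0$. Then (3.10) and $\rho\ell\ge2$ give

$$E\le C\lambda^2\big(\delta^{-1}\|z\|^2_{(0,2\ell)}+\ell\big). \tag{3.11}$$

The function $w=x^{k/2}z$ satisfies

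$$w''+(A+B+\sigma x^{-2})w=x^{k/2}\mathcal Pz. \tag{3.12}$$

On $I=[\epsilon_0/\rho,\ell]$ consider the energy

$$e(x)=|w'|_0^2+((A+B)w,w)\asymp x^k\big(|z'|_0^2+\rho^2|z|_0^2\big).$$

By (3.12),

$$|e'|\le C\big(\rho^{-1}x^{-2}+\lambda^2\rho^{-2}\big)e+2x^{k/2}|\mathcal Pz|_0\,e^{1/2}.$$

The coefficient of $e$ has bounded integral over $I$, and $\int_Ix^{k/2}|\mathcal Pz|_0\,dx\le C\lambda\ell^{1/2}$. Gronwall's inequality in both directions gives

$$\sup_Ie\le C\big(\inf_Ie+\lambda^2\ell\big).$$

By (3.1), $e(\epsilon_0/\rho)\le C(\mathsf n^2+\lambda^2\ell)$. The same estimate (3.1) controls the part of $E$ coming from $(0,\epsilon_0/\rho)$. This proves the first inequality in (3.8).

By (3.2), $\mathsf n^2\le C(e(\epsilon_0/\rho)+\lambda^2\ell)$. Since $|I|\ge\ell/2$, we have $\inf_Ie\le CE$. Together with (3.11), this proves the second inequality. ∎

Take $\delta=\delta_0$, sum (3.8) and (3.9), and use (3.6) for the boundedly many remaining indices. By (3.7) we obtain hidden regularity for packets:

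$$\|\chi Nu\|_{Y^s}\le C\lambda^s. \tag{3.13}$$

## 4. Propagation of energy

### 4.1. A multiplier inequality

Let $z$ be smooth and compactly supported in $[0,x_0)\times\Sigma$, with $z'(0)=0$. Let $f(x)$ be real, smooth, and a multiple of $x$ near $0$. Put $G=f'+kf/x$. Integration by parts gives

$$-\operatorname{Re}\langle Pz,2fz'+Gz\rangle=2\langle f'z',z'\rangle+\langle fR'z,z\rangle-\tfrac12\langle(G''+kG'/x)z,z\rangle .$$

The boundary terms vanish because $k>-1$.

Take $f=F(x/\ell)$, where $F$ is nondecreasing, $F(s)=s$ on $[0,1]$, and $F$ is constant on $[2,\infty)$. Then $G$ is constant on $(0,\ell)$, and we obtain

$$2\ell^{-1}\|z'\|^2_{(0,\ell)}+\langle fR'z,z\rangle\le C\ell^{-3}\|z\|^2_{(\ell,x_0)}+C\|Pz\|\big(\|z'\|+\ell^{-1}\|z\|\big). \tag{4.1}$$

For $z=\zeta\chi v$ and fixed small $\ell$, this gives

$$\limsup_{h\to0}\|h\chi v'\|^2_{(0,\ell)}\le C\ell. \tag{4.2}$$

### 4.2. The measure

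Consider a sequence of packets with $h\to0$. We pass to subsequences freely.

In the interior, $u=\varphi v$ satisfies $h^2(\partial_t^2-\Delta)u=O(h^2)$ in $L^2_{\rm loc}$. Its semiclassical measure $\mu^\circ$ is therefore supported in $\{p=0,\ \frac12\le-\tau\le2\}$ and invariant under $H_p$.

The sharp Gårding inequality on $\Sigma$ also gives a nonnegative measure $\mu^{\rm tan}$ on $[0,x_0)\times T^*\Sigma$ such that $\langle\operatorname{Op}(b)v,v\rangle\to\int b\,d\mu^{\rm tan}$. Over $x>0$ it is the projection of $\mu^\circ$. Define

$$\mu=\mu^\circ+(\mathbf 1_{x=0}\,\mu^{\rm tan})\otimes\delta_{\xi=0}.$$

By (4.2), $hv'$ carries no mass at $x=0$. Hence, for $b\in C_c^\infty([0,x_0)\times T^*\Sigma)$,

$$\langle\operatorname{Op}(b)(hD_x)^iv,(hD_x)^jv\rangle\to\int b\,\xi^{i+j}d\mu,\qquad i,j\in\{0,1\}. \tag{4.3}$$

By Lemma 2.2 no mass escapes to infinite frequency. So symbols polynomial in $(\tau,\eta)$ are allowed in (4.3), and the time marginal of $\mu$ is $dt$.

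Pairing $h^2Pv=0$ with $\operatorname{Op}(b)v$ and using (4.3) shows that $p=0$ on the boundary part of $\mu$ as well. Let $\bar\mu$ be the image of $\tau^2\mu$ on $\mathbb R\times S^*M$, obtained by dividing the spatial covector by $|\tau|$. This map sends $H_p$ to $2\tau(\partial_t+\mathcal G)$. By construction, $\bar\mu$ gives no mass to transversal points.

**Theorem 4.1.** *For each $T>0$ there is a finite nonzero positive measure $\mathbb P$ on generalized geodesics such that, over $(0,T)$,*

$$\bar\mu=\int dt\otimes\delta_{\gamma(t)}\ d\mathbb P(\gamma).$$

*Proof.* **Step 1: there is no mass at diffractive points.** Let $b\in C_c^\infty(T^*\Sigma)$ be real and supported where $r'|_{x=0}>0$. Put

$$a_\epsilon=\phi(x/\epsilon)\phi(r_0/\epsilon)\,b,\qquad z=\operatorname{Op}(a_\epsilon)v .$$

For small $\epsilon$ we have $r'\ge2c_0>0$ on the support of $a_\epsilon$, with $c_0$ independent of $\epsilon$. Apply (4.1) with $\ell=K\lambda^{-2/3}$. Gårding's inequality at each $x$ gives

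$$\langle fR'z,z\rangle\ge c_0\lambda^2\|f^{1/2}z\|^2-o(\lambda^2).$$

We have $f\ge1$ for $x\ge\ell$, and $\ell^{-3}=K^{-3}\lambda^2$. So for $K$ large, independently of $\epsilon$, the first term on the right of (4.1) is absorbed. By (2.1) with a cutoff,

$$\|z\|^2_{(0,\ell)}\le C\ell^2\|z'\|^2_{(0,\ell)}+C\|f^{1/2}z\|^2_{(0,\ell)} .$$

Since $\lambda^2\ell^2=K^3/\ell$, we conclude that $\|z\|^2\le C\|hPz\|\,\|hz'\|+o(1)$. By (4.3),

$$\int a_\epsilon^2\,d\mu\le C\,\|\epsilon^{1/2}H_pa_\epsilon\|_{L^2(\mu)}\ \|\epsilon^{-1/2}\xi a_\epsilon\|_{L^2(\mu)},$$

with $C$ independent of $\epsilon$.

On $\operatorname{supp}a_\epsilon\cap\{p=0\}$ we have $\xi^2=r_0+O(x)=O(\epsilon)$ and $H_pr_0=O(x)=O(\epsilon)$. Both functions on the right are therefore bounded. The second tends to zero pointwise: either $x=r_0=0$, in which case $\xi=0$, or $a_\epsilon$ eventually vanishes at the point. Dominated convergence gives $\int_{x=0}b^2d\mu=0$.

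**Step 2: the transport equation.** Let $a\in C_c^\infty(\mathbb R\times S^*M)$, and suppose that $a|_{x=0}$ is a smooth function $b(t,y,\eta)$. We claim that

$$\int(\partial_t+\mathcal G)a\,d\bar\mu=0. \tag{4.4}$$

For $a=\zeta b$, let $\tilde b$ be a compactly supported symbol equal to $\tau^2b(t,y,\eta/|\tau|)$ near the support of $\mu^{\rm tan}$. The operator $\operatorname{Op}(\tilde b)$ commutes exactly with $\partial_x^2+\frac kx\partial_x$. So (4.4) follows from $\langle h[P,\zeta\operatorname{Op}(\tilde b)]v,v\rangle=0$ and (4.3).

It remains to treat $a=O(x)$. Apply interior invariance to $(1-\phi(x/\epsilon))a$. The derivative of the cutoff contributes a bounded term that tends to zero pointwise. This gives (4.4) with the integral restricted to the interior. The boundary contributes nothing, because there $\xi=0$ almost everywhere, so that $\partial_t+\mathcal G$ is tangent to $\{x=0\}$.

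**Step 3: superposition.** Define $\iota:S^*M\to\mathbb R^m$ as follows. Its components are an embedding of $M$, together with the pairings of the covector with finitely many vector fields that generate the smooth vector fields tangent to $\Gamma$. The map $\iota$ identifies each transversal point with its reflection and is otherwise injective. Smooth compactly supported functions of $(t,\iota)$ are allowed in (4.4).

Hence $\iota_*\bar\mu$ has constant positive mass in time. It solves a continuity equation with the bounded Borel vector field $\mathcal G\iota$, which is well defined off the null set of transversal points.

The superposition principle [AGS, Lemma 8.1.2 and Theorem 8.2.1] states that a nonnegative finite-mass solution of such an equation is an integral of measures $dt\otimes\delta_{\gamma(t)}$, over Lipschitz curves that solve the associated ODE almost everywhere. By Step 1 and Fubini's theorem, almost every curve spends zero time at transversal and diffractive points.

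**Step 4: these curves are generalized geodesics.** In the interior they are geodesics. Near $\Gamma$, the coordinates $x,y,\eta$ are locally smooth functions of $\iota$. So they, and $\xi^2=r$, are Lipschitz along the curve. The geodesic equations for $(y,\eta)$ do not involve $\xi$, so they hold at all times. Moreover, almost everywhere,

$$\dot x=\xi,\qquad \tfrac{d}{dt}\xi^2=2\kappa\xi,\qquad |\dot r_0|\le Cx. \tag{4.5}$$

Let $t_0$ be a time with $x(t_0)=0$. There are three cases.

*The point is transversal or diffractive.* All boundary times near $t_0$ are then of one of these two types, so they form a null set. Between two of them, $x$ would have a positive local maximum, where $\xi=0$ and $\kappa\le0$. This is impossible near $t_0$. So $t_0$ is an isolated boundary time. The curve reflects in the transversal case, and continues as a geodesic in the diffractive case.

*The point is gliding.* Near $t_0$ we have $r_0\ge\xi^2+cx$, so $|\dot r_0|\le Cr_0$. Since $r_0(t_0)=0$, we get $r_0=x=\xi=0$ near $t_0$. The curve glides on a neighbourhood of $t_0$.

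*The point has $\xi=\kappa=0$.* By (4.5), $\sup_{|t-t_0|\le s}\xi^2\le o(s)\sup_{|t-t_0|\le s}|\xi|$. Hence $\xi=o(|t-t_0|)$, and the curve is differentiable at $t_0$ with velocity $\mathcal G$. ∎

## 5. Waves with vanishing trace

**Proposition 5.1.** *Let $\chi\in C_c^\infty(\Sigma)$ be real and put $a=\zeta\chi$. If a sequence of packets satisfies $\|\chi Nu\|_{Y^1}=o(\lambda)$, then*

$$\int(\partial_t+\mathcal G)(\xi a^2)\,d\bar\mu=0 .$$

*Proof.* By (3.7), $\sum\mathsf n_j^2=o(\lambda^2)$. Fix $\delta\le\delta_0$ and $K\ge1$, and put

$$\ell=K\lambda^{-2/3},\qquad z=av,\qquad f(x)=\big(1-\phi(x/\ell)\big)\,\phi\Big(\frac{\delta A}{2\lambda^2x}\Big).$$

The self-adjoint operator $f(x)$ vanishes for $x\le\ell$, and $\|xf'(x)\|\le C$. In this proof, $C$ and the $O(\cdot)$ constants are independent of $\delta$ and $K$.

**Step 1: the region where $f\neq1$ contributes little.** Define

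$$\mathcal R=\big\||f'|^{1/2}z'\big\|^2+\big\||f'A|^{1/2}z\big\|^2+\lambda^2\|xf'z\|^2+\lambda^2\|(1-f)z\|^2+\|(1-f)z'\|^2 .$$

We claim that

$$\limsup_{h\to0}h^2\mathcal R\le C\delta. \tag{5.1}$$

All operators in $\mathcal R$ are functions of $A$, so we may estimate each $\Pi_jz$ separately. Choose $j_0$, independent of $\lambda$, with two properties. First, $\delta8^{|j|}\ge2$ and $\ell_j\ge32\ell$ for $|j|\ge j_0$. Second, the right sides of (3.9) for $j\le-j_0$ sum to at most $\delta\lambda^2$.

Let $|j|\ge j_0$. On the range of $\Pi_j$ we have $f=0$ for $x\le\ell_j/16$ and $f=1$ for $x\ge\ell_j$. Since $\lambda^2\le\rho_j^2/\ell_j$, the contribution to $\mathcal R$ is at most $CE_j$. By Proposition 3.2, these contributions sum to at most $C\delta\lambda^2+o(\lambda^2)$.

Let $|j|<j_0$. On the range of $\Pi_j$, both $1-f$ and $f'$ vanish for $x\ge S/\rho_j$, with $S$ independent of $\lambda$. Also $\|f'\|\le C\rho_j$ and $\lambda^2\le\rho_j^3$. By (3.1), the contribution is at most $C_S(\mathsf n_j^2+\lambda^2/\rho_j)=o(\lambda^2)$. This proves (5.1).

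**Step 2: the multiplier $f\partial_x$.** Put $w=x^{k/2}z$ and $U=A+B+\sigma x^{-2}$, so that $w''+Uw=x^{k/2}\mathcal Pz$. Integrate the $x$-derivative of $(fw',w')+\operatorname{Re}(fUw,w)$. This gives

$$0=\operatorname{Re}\int\Big[(f'w',w')+(f'Uw,w)+(fU'w,w)+([B,f]w,w')+2(x^{k/2}\mathcal Pz,fw')\Big]dx .$$

The integrand is supported in $x\ge\ell$. We use $w'=x^{k/2}(z'+kz/(2x))$, together with $\|B(x)\|\le C\lambda^2x$ and $\lambda\|z\|+\|z'\|+\|\mathcal Pz\|\le C\lambda$.

* The first two terms contribute $O(\mathcal R+\lambda\mathcal R^{1/2}+\ell^{-3})$.
* The third contributes $\langle B'z,z\rangle+O(\lambda\mathcal R^{1/2}+\ell^{-3})$.
* By (2.3), $\|[B,f]\|\le C\frac{\delta}{\lambda^2x}\lambda^3x=C\delta\lambda$. So the fourth contributes $O(\delta\lambda^2)$.
* The fifth contributes $2\operatorname{Re}\langle\mathcal Pz,z'\rangle+O(\lambda\mathcal R^{1/2}+\lambda/\ell)$.

Therefore

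$$\limsup_{h\to0}h^2\big|\langle B'z,z\rangle+2\operatorname{Re}\langle\mathcal Pz,z'\rangle\big|\le C(\delta^{1/2}+K^{-3}).$$

The left side does not depend on $\delta$ or $K$, so it is zero. On the other hand, $\mathcal Pz=[P,a]v+O(1)$ in norm, and (4.3) gives

$$h^2\big(\langle B'z,z\rangle+2\operatorname{Re}\langle\mathcal Pz,z'\rangle\big)\to\int(r'a^2-2\xi aH_pa)\,d\mu=-\int H_p(\xi a^2)\,d\mu .$$

The last expression equals $2\int(\partial_t+\mathcal G)(\xi a^2)\,d\bar\mu$. ∎

**Proposition 5.2.** *Under the hypotheses of Theorem 1(b), all packets of sufficiently large frequency satisfy $\|\chi Nu\|_{Y^s}\ge c\lambda^s$.*

*Proof.* Otherwise, by (3.7), there is a sequence to which Proposition 5.1 applies. For a curve $\gamma$ from Theorem 4.1 put

$$I(\gamma)=\int_0^T\big[(\partial_t+\mathcal G)(\xi a^2)\big](t,\gamma(t))\,dt .$$

Then $\int I\,d\mathbb P=0$. We show that $I(\gamma)<0$, which is a contradiction.

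A maximal interval $(t_1,t_2)$ on which $\gamma$ lies in the interior contributes $(\xi a^2)(t_2-)-(\xi a^2)(t_1+)$. Each endpoint contributes a nonpositive amount, because $\xi\le0$ on arrival at $\Gamma$, $\xi\ge0$ on departure, and $\chi=0$ at $t=0$ and $t=T$. A reflection at which $\chi\ne0$ contributes a strictly negative amount.

The boundary times contribute $\int_{\{x=0\}}\kappa\chi^2dt$. This is nonpositive, because no time is spent at transversal or diffractive points. If $\gamma$ has a gliding point with $\chi\ne0$, it glides on an interval, and this integral is strictly negative.

By GCC, at least one of the strictly negative contributions occurs. ∎

## 6. Unique continuation for eigenfunctions

The next lemma is of a type proved by Mazzeo [M]. We give a short direct proof.

**Lemma 6.1.** *If $w$ is in an eigenspace of $L$ and $Nw=0$ on a nonempty open subset of $\Gamma$, then $w=0$.*

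*Proof.* By Lemma 2.1, $w/\varphi$ has a Taylor series $\sum v_j(y)x^j$ with $v_1=0$. The equation expresses $(j+2)(j+1+k)v_{j+2}$ through differential operators applied to $v_0,\dots,v_j$. Hence $w$ vanishes to infinite order on the open set. Centre the coordinates $y$ at a point of this set. Nearby we have $|\Delta w|\le Cx^{-2}|w|$.

On $0<x\le1/(4K)$, for parameters $m,K,\alpha\ge1$, define

$$\psi=-x+Kx^2-|y|^2,\qquad\Phi=-m\log x+\alpha\psi,\qquad b_1=\frac mx+\alpha,\qquad b_2=\frac m{x^2}+2K\alpha .$$

With constants independent of the three parameters,

$$\nabla^2\Phi=b_2\,dx^2+O(b_1),\qquad \tfrac12b_1\le-\Phi'\le|\nabla\Phi|\le Cb_1,$$

$$b_2\ge2Kb_1,\qquad|\Delta^2\Phi|\le Cm^{-2}b_2b_1^2 .$$

Let $z$ be smooth, supported in this patch, and flat at $x=0$. The symmetric part of $e^\Phi\Delta e^{-\Phi}$ is $\mathsf S=\Delta+|\nabla\Phi|^2$. Expanding the square and dropping the square of the antisymmetric part gives

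$$\int|e^\Phi\Delta(e^{-\Phi}z)|^2\ge\int\Big[|\mathsf Sz|^2+4\nabla^2\Phi(\nabla z,\nabla\bar z)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|z|^2\Big].$$

The right side is at least

$$\int\Big[|\mathsf Sz|^2+(1-Cm^{-2})b_2b_1^2|z|^2-Cb_1|\nabla z|^2-Cb_1^3|z|^2\Big].$$

Pairing $\mathsf Sz$ with $b_1z$ gives $C\int b_1|\nabla z|^2\le\int|\mathsf Sz|^2+C'\int b_1^3|z|^2$. For large $K$ and $m$, the lower bound is therefore at least

$$\tfrac12\int b_2b_1^2|z|^2\ge\tfrac12m^3\int x^{-4}|z|^2 .$$

Take $z=e^\Phi\phi(\psi/\epsilon)w$. For small $\epsilon$ it is supported in the patch, because $\psi\le-\frac34x-|y|^2$. Fix $m$ large enough to absorb the term coming from $|\Delta w|\le Cx^{-2}|w|$. The commutator with the cutoff is flat at $x=0$ and supported in $\psi\le-\epsilon$. Hence

$$\int_{\psi>-\epsilon}e^{2\alpha\psi}|w|^2\le Ce^{-2\alpha\epsilon},$$

with $C$ independent of $\alpha$. Letting $\alpha\to\infty$ shows that $w$ vanishes on an open set. Interior unique continuation and the connectedness of $M$ give $w=0$. ∎

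## 7. Proof of Theorem 1

**Part (a).** Apart from finitely many low modes, a solution is an orthogonal sum of multiples of packets and conjugate packets of dyadic frequencies. By Lemma 2.2, their traces multiplied by $\chi$ are almost orthogonal in $Y^s$. So (3.13) implies (a).

**Part (b).** First let $u$ have no low modes. Let $\psi$ be smooth and compactly supported in $(\frac12,2)$ or in $(-2,-\frac12)$. Taylor's formula in the convolution kernel of $\psi(hD_t)$ gives

$$\psi(hD_t)(\chi Nu)=\sum_{i<i_0}\frac{h^i}{i!}(D_t^i\chi)\,N\psi^{(i)}(hD_t)u+\mathrm{Rem}.$$

Given $m$, we have $\|\mathrm{Rem}\|_{H^m(\Sigma)}\le Ch^m\|u\|_{\mathcal E^{-m}}$ if $i_0$ is large. For dyadic pieces of $u$ of frequency at most $16\lambda$, this follows from the polynomial bounds. For higher pieces the sum vanishes, and the left side is negligible by Lemma 2.2.

Apply Proposition 5.2 to the term $i=0$, and (3.13) to the other terms. For small $h$ we get

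$$\|\psi(hD_t)u\|_{\mathcal E^s}\le C\|\psi(hD_t)(\chi Nu)\|_{Y^s}+Ch^{1/2}\|u\|_{\mathcal E^{s-1/2}} .$$

Square and sum over dyadic $h$ and both signs, and restore the low modes. This gives

$$\|u\|_{\mathcal E^s}\le C\|\chi Nu\|_{Y^s}+C\|u\|_{\mathcal E^{s-1/2}}. \tag{7.1}$$

The argument also shows that the left side is finite whenever the right side is.

Let $\mathcal I=\{u\in\mathcal E^s:\chi Nu=0\}$. By (7.1) and the compactness of $\mathcal E^s\subset\mathcal E^{s-1/2}$, this space is finite-dimensional. Iterating (7.1) shows that it lies in every $\mathcal E^{s'}$. Its defining condition says that $Nu$ vanishes on an open set, so $\partial_t$ maps $\mathcal I$ to itself.

If $\mathcal I\neq0$, then $\partial_t$ has an eigenvector $e^{\alpha t}w$ in $\mathcal I$. Then $Lw=-\alpha^2w$, and $Nw$ vanishes on a nonempty open subset of $\Gamma$. This contradicts Lemma 6.1. So $\mathcal I=0$, and the usual compactness argument removes the last term of (7.1).

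**Part (c).** We use the following facts, valid when all contacts have finite order ([MS], [H, §24.3]). Generalized geodesics exist for all time, are determined by any one of their points, and depend continuously on that point. On a compact time interval, each consists of finitely many interior geodesic arcs and gliding arcs.

Suppose that $\gamma$ violates GCC. We first construct packets with $\bar\mu=dt\otimes\delta_{\gamma(t)}$.

If some $\gamma(t_0)$ is an interior point, take normalized coherent states $w_h$ at that point, supported in the interior. Then $\|(h^2L-1)w_h\|_{L^2}\to0$. Project $w_h$ to frequencies in $[\lambda/2,2\lambda]$, normalize, and take the packet with this value at $t_0$. For $t$ near $t_0$, it differs by $o(\lambda)$ in energy norm from the usual Gaussian beam along $\gamma$. So $\bar\mu=dt\otimes\delta_{\gamma(t)}$ near $t_0$. By Theorem 4.1 and uniqueness, the same holds on $(0,T)$. If $\gamma$ stays in the boundary, approximate it by generalized geodesics through interior points and take a diagonal sequence.

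For this sequence $\chi^2\mu$ has no mass at $x=0$, because $\chi$ vanishes on the gliding arcs. By (3.6), $\mathsf n_j=o(\lambda)$ for each fixed $j$. By (3.9), it follows that $\sum_{j\le0}\mathsf n_j^2=o(\lambda^2)$.

For $j>0$ we have $2\ell_j\le8\delta h^2A$ on the range of $\Pi_j$. Therefore

$$\sum_{j>0}\|z_j\|^2_{(0,2\ell_j)}\le\big\|\mathbf 1_{\{x\le8\delta h^2A\}}\chi v\big\|^2 .$$

Approximate the indicator from above by smooth functions of $(x,h^2A)$, and recall that $h^2A$ has symbol $r_0$. Then (3.7) and (3.8) give

$$\limsup_{h\to0}h^2\|\chi Nu\|^2_{Y^1}\le C\delta+\frac C\delta\int_0^T\big(\mathbf 1_{\{x\le C\delta|r_0|\}}\,\chi^2\big)(t,\gamma(t))\,dt. \tag{7.2}$$

Gliding arcs contribute nothing to this integral. On an interior arc, for small $\delta$, only times near a boundary endpoint $t_1$ can contribute.

* If $t_1$ is transversal, then $\chi$ vanishes there, and the relevant times satisfy $|t-t_1|\le C\delta$. The contribution is $O(\delta^3)$.
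* If $t_1$ is tangential, then $x\asymp|t-t_1|^m$ for some $m$, while $r_0=O(|t-t_1|^{m+1})$ by (4.5). For small $\delta$ there is no contribution.

So the right side of (7.2) tends to zero with $\delta$. By (3.7), $\|\chi Nu\|_{Y^s}=o(\lambda^s)$, whereas $\|u\|_{\mathcal E^s}\asymp\lambda^s$. The estimate in (b) fails. ∎

## 8. Proofs of the corollaries

**Corollary 2.** We have $\langle D\rangle^{2/3}\le\Lambda\le2\langle D\rangle$, and $\{s_-,s_+\}=\{1-\beta,\,1-\frac23\beta\}$. Hence

$$Y^{s_+}\subset L^2(\Sigma)\subset Y^{s_-}.$$

For the upper bound, apply Theorem 1(a) on a larger time interval, with $\chi=1$ on $[0,T]\times\Gamma$. For the lower bound, apply Theorem 1(b) with a smooth $\chi$ such that $\{\chi\ne0\}=\mathcal U$.

Now let $M$ be the unit ball, with $V=0$ and $\varphi$ radial. Take $\chi=\chi(t)$ positive exactly on $(0,3)$, so that GCC holds. Let $w$ be a normalized eigenfunction with eigenvalue $\omega^2$, whose angular part is a spherical harmonic $\Theta$ with $-\Delta_\Gamma\Theta=m^2\Theta$. Theorem 1 for the solution $e^{\mathrm i\omega t}w$ gives

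$$\omega^2\asymp\|Nw\|^2_{L^2(\Gamma)}\int\Lambda(\tau,m)^{2\beta}\,|\hat\chi(\tau-\omega)|^2d\tau. \tag{8.1}$$

For radial eigenfunctions ($m=0$), the integral is comparable to $\omega^{2\beta}$. So $\|Nw\|_{L^2(\Gamma)}\asymp\omega^{\nu+1/2}$.

Next let $m\to\infty$, and take the lowest eigenvalue with angular part $\Theta$. The quadratic form of $\mathcal L$ gives $\omega^2\ge m^2-C$. The trial function $\phi(m^{2/3}x)\Theta(y)$ gives $\omega^2\le m^2+Cm^{4/3}$. The integral in (8.1) is then comparable to $\omega^{4\beta/3}$. So $\|Nw\|_{L^2(\Gamma)}\asymp\omega^{2(\nu+1)/3}$.

These two families show that both exponents are optimal, for every $T$. ∎

**Corollary 3.** (a) By (1.2), the map from $f$ to the state reached with control $\chi f$ is the adjoint of $\chi N:\mathcal E^s\to Y^s$, under the identification $(\mathcal E^s)^*=\mathcal E^{1-s}$. By Theorem 1, $\chi N$ is bounded and bounded below. Its adjoint is therefore bounded and onto. For $s=s_-$ we have $(Y^{s_-})^*\subset L^2(\Sigma)$, and the second statement follows by linearity.

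(b) We use transmutation, as in Ervedoza–Zuazua [EZ]. Take a nonzero $b\ge0$ of Gevrey class $3/2$, supported in $(T/4,T/2)$. The series

$$\mathsf k(t,s)=\sum_{j\ge0}(-1)^jb^{(j)}(t)\frac{s^{2j}}{(2j)!}$$

converges for all $s$, and $\partial_t\mathsf k+\partial_s^2\mathsf k=0$. For $w_0\in L^2(M)$, the function $u(s)=\int\mathsf k(t,s)e^{-tL}w_0\,dt$ therefore solves (1.1), with $u(0)=\int b(t)e^{-tL}w_0\,dt$. The spectral theorem and Corollary 2 give

$$\|e^{-TL}w_0\|_{L^2}\le C\|u(0)\|_{\mathcal H^{s_-}}\le C\|Nu\|_{L^2((0,T_0)\times\Gamma_0)}\le C\|Ne^{-tL}w_0\|_{L^2((T/4,T/2)\times\Gamma_0)} .$$

Null controllability follows by duality. ∎

**Corollary 4.** Here $|2\beta|<1$. On the eigenspace $-\Delta_\Gamma=m^2$, with $a=(1+m)^{1/3}$, we have

$$\Lambda(\tau,m)^{2\beta}\asymp(|\tau-m|+a)^\beta\,(|\tau+m|+a)^\beta .$$

This is the geometric mean of two Muckenhoupt $A_2$ weights with uniform constants, so it is itself such a weight. The Hilbert transform is bounded on $L^2$ with an $A_2$ weight [HMW]. Hence multiplication by $\mathbf 1_{t>t_1}$ is bounded on $Y^1$, uniformly in $t_1$. Duhamel's formula and Theorem 1(a) now give, for $u_{tt}+Lu=F$,

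$$\|\chi Nu\|_{Y^1}\le C\|(u,u_t)(0)\|_{\mathcal E^1}+C\|F\|_{L^1(0,T;L^2)}. \tag{8.2}$$

Hardy's inequality and the energy estimate bound the lower order terms in $L^1(0,T;L^2)$. This proves the first statement.

Let $X=0$, and extend $V_1$ by zero in time. By (8.2), the observation map differs from the unperturbed one by a map bounded by $C\|u/d\|_{L^2((0,T)\times M)}$. We show that $u\mapsto u/d$ is compact.

Put $z=\zeta\vartheta(t)u/\varphi$, where the cutoff $\vartheta$ equals $1$ on $[0,T]$. Inequality (4.1) extends to $z$ by density. Together with (2.1) for $m=k-2>-1$, it gives

$$\|z/x\|^2_{(0,\ell/2)}\le C\ell\,\|u\|_{\mathcal E^1}^2+C_\ell\|u\|_{\mathcal E^1}\|z\| .$$

If the data tend weakly to zero in $\mathcal E^1$, then $u\to0$ in $L^2$ on bounded time intervals. Since $\ell$ is arbitrary, $u/d\to0$ in $L^2((0,T)\times M)$. The observation map is thus a compact perturbation of an operator that is bounded below. It therefore has closed range and finite-dimensional kernel. ∎
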